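\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{hyp}{Hypothesis}
\newtheorem*{exampl}{Examples}
\newtheorem*{hist}{History}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\I}{\mathcal I}

\begin{document}

\title[Uniqueness of stable relativistic stars]{Uniqueness of stable relativistic stars with nonincreasing adiabatic index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the static, spherically symmetric gaseous stars of general relativity for a causal equation of state whose adiabatic index is at least $1$, is nonincreasing in the density, and exceeds $4/3$ at vacuum. We prove that there is a critical central density $\rho_*$ such that a star is linearly stable under radial perturbations if and only if its central density is at most $\rho_*$. The mass increases strictly up to $\rho_*$, where it has a nondegenerate maximum, and this is its only global maximum. Hence stability is never regained, and a stable star is determined by its mass. The result applies to the neutron stars of Oppenheimer and Volkoff, to white dwarfs with Chandrasekhar's equation of state, and to relativistic polytropes of exponent in $(4/3,2]$.
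\end{abstract}
\maketitle

\section{Introduction}

Let $P\in C^\infty(0,\infty)$ satisfy $P'>0$ and $P(0+)=0$. In units $G=c=1$, a static spherical star with energy density $\rho$ and pressure $p=P(\rho)$ is a solution of the Tolman--Oppenheimer--Volkoff system
\begin{equation}\label{tov}
\left\{\begin{aligned}
&m_r=4\pi r^2\rho,\qquad p_r=-(\rho+p)\,\frac{m+4\pi r^3p}{r(r-2m)}\quad\text{in }(0,R),\\
&m(0)=0,\quad \rho(0)=\rho_c,\quad \rho>0\ \text{ in }[0,R),\quad \rho(R)=0.
\end{aligned}\right.
\end{equation}
Its mass is $M=m(R)$. The metric coefficients are given by $e^{-2\lambda}=1-2m/r$, $\nu_r=-p_r/(\rho+p)$ and $\nu(R)=-\lambda(R)$. The adiabatic index is
\[
\Gamma(\rho)=\frac{(\rho+P(\rho))P'(\rho)}{P(\rho)}.
\]
The linearized radial pulsations of the star have the potential energy
\begin{equation}\label{Q}
Q(\zeta)=\int_0^R\frac{e^{\lambda+3\nu}}{r^2}\left[\Gamma p\,\zeta_r^2+\left(\frac{4p_r}{r}-\frac{p_r^2}{\rho+p}+8\pi e^{2\lambda}p(\rho+p)\right)\zeta^2\right]dr,
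\end{equation}
see {\sc Chandrasekhar} \cite{Ch} or \cite[Chapter 26]{MTW}. As usual, the star is called \emph{stable} if $Q\geq0$ on $C_c^1(0,R)$, and \emph{unstable} otherwise. This paper determines the set of stable stars for a class of equations of state which contains the classical ones.

\begin{hist}
{\sc Oppenheimer--Volkoff} \cite{OV} integrated \eqref{tov} numerically for the ideal neutron gas and found a maximal mass. {\sc Harrison--Thorne--Wakano--Wheeler} \cite{HTWW} related changes of stability to the extrema of $\rho_c\mapsto M$. From numerical and asymptotic calculations they concluded that no star denser than the heaviest neutron star is stable. Such a statement needs a condition on $P$. Indeed {\sc Gerlach} \cite{Ge} observed that a further stable branch, a ``third family'', may appear when the speed of sound rises abruptly. Models with two stable stars of equal mass, or ``twins'', were computed by {\sc Glendenning--Kettner} \cite{GK}.

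On the rigorous side, the spiral described by $(R,M)$ as $\rho_c\to\infty$ was established by {\sc Makino} \cite{Ma} and {\sc Heinzle--R\"ohr--Uggla} \cite{HRU}. The closest results are those of {\sc Had\v zi\'c--Lin--Rein} \cite{HLR} and {\sc Had\v zi\'c--Lin} \cite{HL}, for laws which are polytropic at low density and linear at high density. They prove that stars are stable for small $\rho_c$, and that the number of growing modes tends to infinity with $\rho_c$. They also prove the turning point principle: this number changes only at extrema of $M$, and it goes up or down according to the direction in which the curve $(R,M)$ bends there. A version for liquid stars was recently obtained by {\sc Hao--Xu} \cite{HX}. These results do not determine the direction of bending at intermediate densities, and it is pointed out in \cite{HL} that stability can in principle be lost and then recovered. To our knowledge the following question has had only numerical answers, even for the equation of state of \cite{OV}:
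\begin{center}
\emph{Is the first maximum of the mass the largest one, and are all denser stars unstable?}
\end{center}
\end{hist}

We show that the answer is yes whenever the adiabatic index does not increase under compression.

\begin{hyp}
We use the following conditions.
\begin{itemize}
\item[(H1)] $\rho P'(\rho)/P(\rho)\to\gamma\in(\frac43,\infty)$ as $\rho\to0$.
\item[(H2)] $P'\leq1$ (causality).
\item[(H3)] $\Gamma$ is nonincreasing and $\Gamma\geq1$.
\end{itemize}
\end{hyp}

Under (H1) and (H2) there is exactly one star for each $\rho_c>0$, and $M$ and $R$ are smooth functions of $\rho_c$ (Lemma \ref{exist}). Our main result is the following.

\begin{theo}\label{main}
Assume {\rm(H1)}, {\rm(H2)} and {\rm(H3)}. Then there exists $\rho_*\in(0,\infty)$ such that:
\begin{itemize}
\item[(i)] the star of central density $\rho_c$ is stable if and only if $\rho_c\leq\rho_*$;
\item[(ii)] $M'>0$ on $(0,\rho_*)$, $M'(\rho_*)=0$, $M''(\rho_*)<0$ and $R'(\rho_*)<0$;
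\item[(iii)] $M(\rho_c)<M(\rho_*)$ for every $\rho_c\neq\rho_*$.
\end{itemize}
\end{theo}

Since $M\to0$ as $\rho_c\to0$ (Lemma \ref{exist}), we obtain at once:

\begin{coro}
Under the same assumptions, there is exactly one stable star of each mass in $(0,M(\rho_*)]$, and there is no star of larger mass.
\end{coro}

\begin{exampl}
The following laws satisfy (H1)--(H3).
\begin{itemize}
\item[(i)] \emph{Ideal Fermi gases.} Up to a common constant factor,
\[
p=\frac13\int_0^x\frac{y^4\,dy}{\sqrt{1+y^2}},\qquad \rho=Ax^3+\int_0^xy^2\sqrt{1+y^2}\,dy,\qquad x>0.
\]
The neutron gas of \cite{OV} has $A=0$. For white dwarfs, $A>0$ accounts for the rest mass of the nuclei. Here $\gamma=\frac53$, $P'<\frac13$, and
\[
\frac1\Gamma=\frac{3p}{xp_x}=3\int_0^1y^4\sqrt{\frac{1+x^2}{1+x^2y^2}}\,dy
\]
increases from $\frac35$ to $\frac34$.
\item[(ii)] \emph{Relativistic polytropes.} Let $p=AN^\gamma$ and $\rho=N+p/(\gamma-1)$, where $N$ is the rest mass density, $A>0$ and $\frac43<\gamma\leq2$. Then $\Gamma\equiv\gamma$ and $P'<\gamma-1$.
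\end{itemize}
\end{exampl}

We also have a local statement, in which (H3) is needed only at the densities present in the star.

\begin{theo}\label{local}
Assume {\rm(H1)} and {\rm(H2)}, and assume that {\rm(H3)} holds on $(0,\rho_1]$. If the star of central density $\rho_1$ is stable, then every star with $\rho_c<\rho_1$ is stable and satisfies $M'(\rho_c)>0$.
\end{theo}

\begin{rema}
Consequently, if (H1) and (H2) hold and $\Gamma\geq1$, then two stable stars can have the same mass only if $\Gamma$ increases somewhere below the larger of their central densities. Realistic models of nuclear matter do contain such a range, and Theorem \ref{main} does not apply to them. Throughout the paper, stability is linear and radial.
\end{rema}

The paper is organized as follows. In Section \ref{sec2} we express stability through the derivative of the solution with respect to its central value. We then state Theorems \ref{ends} and \ref{second}, and deduce Theorems \ref{main} and \ref{local} from them.

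Section \ref{sec3} proves Theorem \ref{ends}, which treats the two ends of the family and the stars which are at least as heavy as all less dense ones.

Section \ref{sec4} proves Theorem \ref{second}, which says that $M''<0$ at every stable critical point of $M$. This is the main step, and it rests on a new identity for the second derivative of the solution with respect to its central value. Counting solutions by finding the direction of the turn at every degenerate one is a familiar strategy for semilinear elliptic equations, see {\sc Korman--Li--Ouyang} \cite{KLO}.

\section{Proof of Theorem \ref{main}.}\label{sec2}

From now on (H1) and (H2) are assumed. We introduce the following functions of the density:
\[
s=\frac{p}{\rho+p},\qquad k=\frac1\Gamma,\qquad \chi=1-s-k,\qquad h=\int_0^p\frac{dp}{\rho+p}.
\]
They satisfy
\begin{equation}\label{thermo}
dh=s\,d\log p,\qquad d\rho=(\rho+p)k\,d\log p,\qquad ds=s\chi\,d\log p .
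\end{equation}
By (H1), $p=\rho^{\gamma+o(1)}$ as $\rho\to0$. Hence the enthalpy $h$ is finite, and as $\rho\to0$ we have $k\to1/\gamma$, $s/h\to1-1/\gamma$ and $\rho/h^3\to\infty$. Since $P'=s/k$, (H2) gives
\begin{equation}\label{causal}
s\leq k,\qquad s\leq\tfrac12 .
\end{equation}

Let $t=\log r$, and denote $\partial_t$ by a dot. Along a solution of \eqref{tov} define
\[
q=4\pi r^3p,\qquad g=\frac{m+q}{r-2m},\qquad \om=\frac{q}{m+q},\qquad v=\frac gs,\qquad n=4+g-2\om .
\]
Because $\rho$ is strictly decreasing in $r$,
\begin{equation}\label{u}
u:=3-2\om-\frac\om s=\frac{3m-4\pi r^3\rho}{m+q}>0\qquad\text{for }r>0 .
\end{equation}
In particular $\om\leq3s$, $\om\leq\frac34$ and $n\geq\frac52$. Using $4\pi r^3(\rho+p)=q/s$ and $q/(r-2m)=\om g$, we obtain from \eqref{tov}
\begin{gather}
\dot p=-vp,\qquad \dot\nu=-\dot h=g,\qquad \dot\lambda+\dot\nu=\om v,\qquad e^{2\lambda}=1+2g(1-\om),\label{basic}\\
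\dot g=\om v(1+g)-g(1+2g-2\om),\qquad \dot\om=\om\bigl(u-(1-\om)v\bigr).\label{gdot}
\end{gather}

We parametrize the solutions by $\ka=h(\rho_c)$, and from now on regard $M$ and $R$ as functions of $\ka$. This change of variable does not affect the assertions of the theorems. The next lemma is essentially known, see \cite{RS,RR}. The use of $h$ as the independent variable is due to {\sc Lindblom} \cite{Li}.

\begin{lemm}\label{exist}
For each $\ka$ there is a unique star, and $R<\infty$. The functions $h$ and $m/r^3$ are smooth in $(r,\ka)$ for $0\leq r<R(\ka)$. As functions of $(h,\ka)$, the quantities $r$, $m$ and all their $\ka$-derivatives are continuous for $0\leq h<\ka$. Finally, $\sup g\to0$ and $M\to0$ as $\ka\to0$.
\end{lemm}

\begin{proof}
With $\bar m=m/r^3$, the problem reads
\[
h(r)=\ka-\int_0^r\frac{y(\bar m+4\pi p)}{1-2y^2\bar m}\,dy,\qquad \bar m(r)=4\pi\int_0^1y^2\rho(h(ry))\,dy .
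\]
The contraction principle gives local existence, uniqueness and smooth dependence on $\ka$. By \eqref{basic} and $\om\leq3s$ we have $\dot\lambda\leq-2\dot h$. Hence $\lambda\leq2\ka$ and $g\leq2(e^{4\ka}-1)$, and the solution continues as long as $h>0$.

Let $C_\ka=\inf_{0<h\leq\ka}\rho/h^3>0$, and note that $h_r\leq-m/r^2$. If $R=\infty$, then $h\geq m/r$, so $\dot m\geq4\pi C_\ka m^3$. Then $m$ blows up at a finite radius, which is impossible since $2m<r$. Thus $R<\infty$. For $r\leq R/2$ we get in the same way $h\geq m/(2r)$ and $\dot m\geq\frac\pi2C_\ka m^3$. Integration over $[R/4,R/2]$ gives $m(R/4)^{-2}\geq\pi C_\ka\log2$. As $\bar m$ is decreasing, $M\leq64\,m(R/4)$. This tends to $0$ with $\ka$, because $C_\ka\to\infty$.

In the variable $h$ the system is
\begin{equation}\label{lind}
\partial_hr=-\frac{r(r-2m)}{m+4\pi r^3p(h)},\qquad \partial_hm=-4\pi\rho(h)\,\frac{r^3(r-2m)}{m+4\pi r^3p(h)} .
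\end{equation}
The right-hand sides and all their $(r,m)$-derivatives are continuous for $r>2m>0$ and $h\geq0$. This gives the assertion up to $h=0$.
\end{proof}

\noindent\emph{Linearization.} Let $\delta$ be the derivative in $\ka$ at fixed $r$, and put
\[
\xi=\frac{\delta m}{4\pi r^3(\rho+p)},\qquad \Delta=\delta-\xi\,\partial_t,\qquad c=\Delta\log p .
\]
Thus $\xi$ is the relative contraction of a fluid shell and $c$ is the relative increase of its pressure. It is classical that this variation solves the pulsation equation at zero frequency, see \cite{HTWW,HLR,HX}. We derive the equation because the intermediate formulas are needed later.

The functions $\xi$ and $c$ are smooth up to $r=0$, where $3\xi=kc$ and $c=1/s>0$. We have $\Delta r=-r\xi$, $\Delta m=q\xi$ and $\Delta q=q(c-3\xi)$. Therefore
\begin{equation}\label{Delta}
\frac{\Delta g}{g}=(1+2g-2\om)\xi+\om c,\qquad \frac{\Delta\om}{\om}=(1-\om)c-(3-2\om)\xi,\qquad \frac{\Delta s}{s}=\chi c .
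\end{equation}
For any function $\phi$,
\begin{equation}\label{comm}
(\Delta\phi)^{\textstyle\cdot}=\Delta\dot\phi-\dot\xi\,\dot\phi .
\end{equation}
Taking $\phi=m$ and then $\phi=\log p$, we find
\begin{equation}\label{lin}
\dot\xi=kc-(3-g)\xi,\qquad \dot c=v\bigl[(1-\om-s)c-n\xi\bigr].
\end{equation}
Where $\xi\neq0$, the quotient $\eta=c/\xi$ satisfies
\begin{equation}\label{ric}
\dot\eta=v\bigl[(1-\om-2s)\eta-n\bigr]+\eta(3-k\eta).
\end{equation}
Let $D$ be the derivative in $\ka$ at fixed $h$. Then $D=\Delta+(c/v)\partial_t$, and so
\begin{equation}\label{D}
Dr=r\Bigl(\frac cv-\xi\Bigr),\qquad Dm=q\xi+4\pi r^3\rho\,\frac cv .
\end{equation}
With $\mu=Dm+4\pi r^2p\,Dr$, these relations can be written as
\begin{equation}\label{mu}
pc=\frac{g\mu}{4\pi r^3},\qquad p\xi=\frac{s\mu}{4\pi r^3}-p\,\frac{Dr}{r}.
\end{equation}
At the surface $h=0$ we have $Dr=R'$, $\mu=M'$ and $D\mu=M''$.

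Let $\I$ be the set of those $\ka$ for which the star is stable.

\begin{lemm}\label{jacobi}
The following are equivalent: {\rm(a)} $\ka\in\I$; {\rm(b)} $\xi>0$ on $[0,R)$; {\rm(c)} $c>0$ on $[0,R)$. If $\ka\notin\I$, then $c<0$ at the first zero of $\xi$.
\end{lemm}

\begin{proof}
Put $Z=r^3e^{-\nu}\xi$ and $f=pe^{\lambda+2\nu}c$. By \eqref{basic} and \eqref{lin},
\begin{equation}\label{SL}
\Pi Z_r=f,\qquad f_r=-WZ,\qquad\text{where}\quad \Pi=\frac{e^{\lambda+3\nu}\Gamma p}{r^2},\quad W=\frac{e^{\lambda+3\nu}(\rho+p)gn}{r^4}>0 .
\end{equation}
In this notation \eqref{Q} is $Q(\zeta)=\int(\Pi\zeta_r^2-W\zeta^2)\,dr$.

If (b) holds, then $Q(\zeta)=\int\Pi Z^2\bigl((\zeta/Z)_r\bigr)^2dr\geq0$. If (b) fails, let $r_0<R$ be the first zero of $\xi$. Then $f(r_0)<0$, since $Z$ and $f$ cannot vanish together. Let $Z_0$ equal $Z$ on $(0,r_0)$ and $0$ on $[r_0,R)$. As $Z=O(r^3)$ and $Z_r=O(r^2)$ at the center, $Z_0$ is a limit of functions in $C^1_c(0,R)$ for the norm $\bigl(\int(\Pi\zeta_r^2+W\zeta^2)\,dr\bigr)^{1/2}$. For $\zeta\in C^1_c(0,R)$ with $\zeta(r_0)=1$ we have $Q(Z_0+\varepsilon\zeta)=2\varepsilon f(r_0)+O(\varepsilon^2)$, so (a) fails.

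If (c) holds, then $Z$ increases, which gives (b). Conversely, if (b) holds then $f$ is strictly decreasing. If $f$ vanished in $(0,R)$, we would have $Z_r\leq-C/p$ near $R$ with $C>0$. Since $p\leq(\rho+p)h=O(R-r)$, this would force $Z\to-\infty$. Hence (c) holds.
\end{proof}

\begin{lemm}\label{surface}
If $\ka\in\I$, then $M'(\ka)\geq0$. If moreover $M'(\ka)=0$, then $R'(\ka)<0$, and
\[
\xi\to-R'/R,\qquad \eta\to4+g(R)\qquad\text{as }r\to R .
\]
\end{lemm}

\begin{proof}
By \eqref{mu}, $f$ extends continuously to $h=0$, where it is a positive multiple of $M'$. So $M'\geq0$ by Lemma \ref{jacobi}. From \eqref{SL} and \eqref{D},
\begin{equation}\label{fh}
\partial_hf=\frac ng\,f-(\rho+p)\,e^{\lambda+2\nu}\,n\,\frac{Dr}{r}.
\end{equation}
Suppose $M'=0$, so that $f=0$ at $h=0$. The coefficient $n/g$ is bounded near $h=0$, and $\partial_hp=\rho+p$. Integrating \eqref{fh}, we get $c\to-(4+g(R))R'/R$. Since $v\to\infty$, \eqref{D} then gives $\xi\to-R'/R$, and thus $R'\leq0$. The pair $(Dr,Dm)$ is a nontrivial solution of the linearization of \eqref{lind}, which is regular up to $h=0$. Hence $(R',M')\neq(0,0)$, and $R'<0$.
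\end{proof}

\begin{lemm}\label{open}
The set $\I$ is relatively closed. If $\ka_0\in\I$, then every $\ka$ close enough to $\ka_0$ with $M'(\ka)>0$ belongs to $\I$.
\end{lemm}

\begin{proof}
By Lemma \ref{jacobi}, instability means that $c<0$ at some interior point, and this is an open condition.

Let $\ka_0\in\I$. By Lemma \ref{surface} there is $h_0>0$ such that one of the inequalities $f>0$, $Dr<0$ holds for all $0\leq h\leq h_0$ and all $\ka$ near $\ka_0$. In the second case \eqref{fh} gives $\partial_hf\geq nf/g$, so again $f>0$ on $[0,h_0]$ when $M'(\ka)>0$. On the remaining compact part of the star, $c>0$ for $\ka$ near $\ka_0$ by continuity. Now apply Lemma \ref{jacobi}.
\end{proof}

The following two theorems are proved in Sections \ref{sec3} and \ref{sec4}.

\begin{theo}\label{ends}
{\rm(i)} All sufficiently small $\ka$ belong to $\I$.

{\rm(ii)} If {\rm(H3)} holds, then the stars of sufficiently large central density are unstable.

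{\rm(iii)} If $M(\ka)\leq M(\ka_1)$ for all $\ka<\ka_1$, then $\ka_1\in\I$.
\end{theo}

\begin{theo}\label{second}
Let $\ka\in\I$ and $M'(\ka)=0$. If {\rm(H3)} holds on $(0,\rho_c]$, then $M''(\ka)<0$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\ka_1=h(\rho_1)\in\I$, and take any $\ka_0\in\I$ with $\ka_0\leq\ka_1$. By Lemma \ref{surface} and Theorem \ref{second}, either $M'(\ka_0)>0$, or $M'(\ka_0)=0>M''(\ka_0)$. In both cases $M'>0$ immediately to the left of $\ka_0$. By Lemma \ref{open}, $\I$ contains a left neighbourhood of $\ka_0$. Since $\I$ is closed, $(0,\ka_1]\subset\I$.

It follows that $M'\geq0$ on $(0,\ka_1]$. At an interior zero of $M'$ we would then have $M''=0$, contrary to Theorem \ref{second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{local}, Lemma \ref{open} and Theorem \ref{ends}(i), (ii), we have $\I=(0,\ka_*]$ with $\ka_*=h(\rho_*)$ for some $\rho_*\in(0,\infty)$, and $M'>0$ on $(0,\ka_*)$. Lemma \ref{open} excludes $M'(\ka_*)>0$. Hence $M'(\ka_*)=0$, and Lemma \ref{surface} and Theorem \ref{second} give $R'(\ka_*)<0$ and $M''(\ka_*)<0$. This proves (i) and (ii).

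If (iii) were false, then, since $M''(\ka_*)<0$, there would be a least $\ka_1>\ka_*$ with $M(\ka_1)=M(\ka_*)$. Theorem \ref{ends}(iii) would give $\ka_1\in\I$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{ends}.}\label{sec3}

Parts (i) and (ii) are contained in \cite{HLR,HL} under somewhat different assumptions on $P$. We give proofs under ours. As in those papers, (ii) comes from a scale invariant limit.

\begin{proof}[Proof of {\rm(i)}]
Fix $\eta_0\in(4,3\gamma)$. As $\ka\to0$, the functions $s,\om,g$ tend to $0$ and $k$ tends to $1/\gamma$, uniformly in the star. So for small $\ka$ we have everywhere
\[
(1-\om-2s)\eta_0>n,\qquad k\eta_0<3 .
\]
At the center $\eta=3/k>\eta_0$. By \eqref{ric}, $\eta>\eta_0$ as long as $\xi>0$. Thus $c$ cannot be negative at a first zero of $\xi$, and Lemma \ref{jacobi} gives $\ka\in\I$.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
By (H3), $k$ increases to a limit $k_\infty\leq1$ as $\rho\to\infty$. Also $p\to\infty$, because $d\log p/d\log\rho=(1-s)/k\geq\frac12$. The linear equation $d(1/s)/d\log p=1-(1-k)/s$ shows that $s\to1-k_\infty$. Consequently $d\log\rho/d\log p\to1$.

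Put $\sigma=P(\rho_c)/\rho_c$ and $a^2=\sigma/(4\pi\rho_c)$, and rescale by
\[
r=a\hat r,\qquad m=\sigma a\hat m,\qquad \rho=\rho_c\hat\rho,\qquad p=\sigma\rho_c\hat p .
\]
Then $\hat p(0)=1$, and
\[
\partial_t\hat m=\hat r^3\hat\rho,\qquad \partial_t\hat p=-v\hat p,\qquad v=\Bigl(\sigma+\frac{\hat\rho}{\hat p}\Bigr)\frac{\hat m+\sigma\hat r^3\hat p}{\hat r-2\sigma\hat m}.
\]
As $\rho_c\to\infty$, $\sigma$ tends to a limit in $[0,1]$, still denoted by $\sigma$. The map $\hat p\mapsto\hat\rho$ tends to the identity in $C^1_{\rm loc}(0,\infty)$. Hence the rescaled solutions converge to the regular solution of the problem with $\hat\rho=\hat p$, uniformly on each interval $[0,\hat r_1]$ on which the latter exists. The coefficients of \eqref{lin} converge as well, with $v=O(\hat r^2)$ uniformly. So the regular solutions of \eqref{lin}, normalized by $c(0)=2$, converge too.

In the limit problem $s=1-k=\sigma/(1+\sigma)$ is constant. The variables $X=\hat m/\hat r$ and $U=\hat r^3\hat p/\hat m\leq3$ satisfy
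\begin{equation}\label{limit}
\dot X=X(U-1),\qquad \dot U=U(3-U-v),\qquad v=\frac{(1+\sigma)(1+\sigma U)X}{1-2\sigma X},
\end{equation}
and $g=sv$, $\om=\sigma U/(1+\sigma U)$. The regular solution of \eqref{lin} is now generated by scaling, and substitution shows that it is
\[
\xi=\frac{U-1}{(1+\sigma)U},\qquad c=2-v+v\xi .
\]
By Lemma \ref{jacobi} it is enough to show that $U<1$ somewhere.

Suppose that $U\geq1$ on the maximal interval of existence. Then $X$ is nondecreasing, $v\geq X$, and $-\partial_t\log(1-2\sigma X)\leq2v$. It follows that $\int v\,dt$ diverges at the right end of the interval. Let $X_*$ be the value of $X$ for which $v=2$ when $U=1$. If $X$ ever exceeded $X_*$, then from that point on $3-U-v\leq-\varepsilon v$ for some $\varepsilon>0$, and so $U\to0$. Hence $X\leq X_*$.

The orbit is therefore bounded, and $X$ converges. By \eqref{limit}, its limit set is the equilibrium $(X_*,1)$. In the coordinates $(\log X,\log U)$ the linearization there has the matrix
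\[
\begin{pmatrix}0&1\\-A&-B\end{pmatrix},\qquad A=\frac{2}{1-2\sigma X_*}\geq2,\qquad B=1+\frac{2\sigma}{1+\sigma}\leq2 .
\]
Since $B^2<4A$, the equilibrium is a focus. Thus $U-1$ changes sign, a contradiction.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
Write $r_1(h)=r(h,\ka_1)$ and $m_1(h)=m(h,\ka_1)$. For $0<\ka<\ka_1$ and $0\leq h\leq\ka$ let
\[
V(h,\ka)=\bigl(r_1(h)-r(h,\ka),\ m_1(h)-m(h,\ka)\bigr),
\]
where $r(\ka,\ka)=m(\ka,\ka)=0$. This vector is continuous, and it never vanishes, by uniqueness for \eqref{lind}. So it has a continuous argument $\Theta(h,\ka)$ with $\Theta(\ka,\ka)\in(0,\frac\pi2)$.

For small $\ka$, Lemma \ref{exist} gives $m/r\leq g<m_1/r_1$ on $0\leq h<\ka$. There the determinant of the vectors $(r_1,m_1)$ and $V$, which equals $m_1r-r_1m$, is positive. Hence $0<\Theta<\frac{3\pi}2$ for small $\ka$. By assumption, $\sin\Theta(0,\ka)\geq0$ for all $\ka<\ka_1$. Therefore $\Theta(0,\ka)\in[0,\pi]$ for small $\ka$, and by continuity for all $\ka<\ka_1$.

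On the convex set $r>2m>0$, the right-hand side of the second equation in \eqref{lind} is nonincreasing in $r$. By the mean value theorem, $\partial_hV=\mathsf A V$ for a continuous matrix $\mathsf A$ on $[0,\ka)$ with $\mathsf A_{21}\leq0$. Thus
\[
\partial_h\Theta\leq C|\sin\Theta|
\]
on compact subsets of $[0,\ka)$. So each of the inequalities $\Theta\leq\pi$ and $\Theta\leq0$ is preserved as $h$ increases. The first holds at $h=0$, and the second fails at $h=\ka$. Hence $0<\Theta\leq\pi$ everywhere, and so $m(h,\ka)\leq m(h,\ka_1)$.

Letting $\ka\uparrow\ka_1$, we get $Dm\geq0$ throughout the star $\ka_1$. If this star were unstable, Lemma \ref{jacobi} and \eqref{D} would give $Dm<0$ at the first zero of $\xi$.
\end{proof}

\section{Proof of Theorem \ref{second}.}\label{sec4}

In this section $\ka\in\I$, $M'(\ka)=0$, and (H3) holds on $(0,\rho_c]$. Thus
\[
k\leq1,\qquad k_1:=\frac{dk}{d\log p}\geq0,
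\]
and $k$ is nonincreasing in $r$. By Lemmas \ref{jacobi} and \ref{surface}, the functions $\xi$, $c$, $\eta$ are positive on $[0,R)$ and have positive limits at $R$. We put $\tau=-\log p$, so that $\partial_\tau=v^{-1}\partial_t$, and we define
\begin{gather*}
z=\eta-2,\qquad S=s\eta,\qquad j=3-k\eta,\qquad b=\frac{1-\om}{n},\qquad \ell=b\eta-1,\\
\Lambda=n\ell-2S,\qquad K=(1-\om)z-1=n\ell+1+g,\qquad E=1+2g+\om z .
\end{gather*}
Note that $0<b\leq\frac14$. Equations \eqref{ric} and \eqref{Delta} become
\begin{equation}\label{short}
\dot\eta=v\Lambda+\eta j,\qquad \Delta g=gE\xi,\qquad \Delta\om=\om K\xi,\qquad \Delta s=S\chi\xi .
\end{equation}
From \eqref{gdot} and $\om\leq s(3-2\om)$ we also have
\begin{equation}\label{gtau}
g_\tau=\om(1+g)-s(1+2g-2\om)\leq s(2+g).
\end{equation}

\noindent\emph{Idea of the proof.} Up to a positive factor, $M''$ is the surface value of $p\,\Delta\eta$. A weighted derivative of $\Delta\eta$ can be computed explicitly, but it has no sign. After we subtract the corrector $\xi\eta\ell j$, it does have one. Lemmas \ref{omega}--\ref{phi} give the necessary bounds on $\eta$. Lemma \ref{identity} is the identity, and Lemma \ref{positive} establishes the sign.

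\begin{lemm}\label{omega}
We have $\eta\,\om_\tau<-\om K$ on $(0,R)$.
\end{lemm}

\begin{proof}
Since $D=\Delta+c\,\partial_\tau$, the claim is that
\[
Y:=-D\log\om=(3-2\om)\xi-\frac{uc}{v}
\]
is positive. By \eqref{thermo}, $\partial_t(3m-4\pi r^3\rho)=kvq/s$, which is asymptotic to a constant times $r^5$ at the center. Hence $u/v\to k\om/(5s)=k(3-2\om)/5$ as $r\to0$, and $Y(0)=\frac25(3-2\om)\xi>0$.

The operator $D$ commutes with $\partial_\tau$, and $Ds=0$. We apply it to
\[
(\log\om)_\tau=\frac uv-1+\om=\frac{s(3-2\om)-\om}{g}-1+\om .
\]
At a zero of $Y$ this gives $Y_\tau=(u/v)\,D\log g$. At such a point $\xi-c/v=-\om c/(g(3-2\om))$, by \eqref{u}. So \eqref{Delta} and \eqref{gdot} yield
\[
D\log g=(1+2g-2\om)\Bigl(\xi-\frac cv\Bigr)+(1+2g)\frac{\om c}{g}
=\frac{\om c}{g}\Bigl(1+2g-\frac{1+2g-2\om}{3-2\om}\Bigr)>0 .
\]
Thus $Y_\tau>0$ at every zero of $Y$, and there can be no first zero.
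\end{proof}

\begin{lemm}\label{cone}
We have $j\geq0$ and $\Lambda<0$ on $[0,R)$.
\end{lemm}

\begin{proof}
We first show that there is no $r_1\in[0,R)$ at which both $j\geq0$ and $\Lambda\geq0$. Suppose there is one. Let $\eta_1=\eta(r_1)$, and consider the function
\[
\Lambda_1=(1-\om-2s)\eta_1-n=(1-\om)(\eta_1-2)-2-g-2s\eta_1 .
\]
Then $\Lambda_1(r_1)\geq0$, so $\eta_1>2$. Also $k\eta_1\leq3$ on $[r_1,R)$. At any point of $[r_1,R)$ where
\begin{equation}\label{closed}
\Lambda_1\geq0,\qquad \eta\geq\eta_1,
\end{equation}
we have $K\geq(1-\om)(\eta_1-2)-1$ and $\chi\eta_1\geq\eta_1-s\eta_1-3$, and therefore
\begin{equation}\label{strict}
K>0,\qquad \chi\eta_1>1+g .
\end{equation}

Conversely, suppose that \eqref{strict} holds on an interval $[r_1,r_2]$. By Lemma \ref{omega} and \eqref{gtau}, on $(r_1,r_2]$
\[
\partial_\tau\Lambda_1=-(\eta_1-2)\om_\tau-g_\tau+2s\chi\eta_1>0 .
\]
Hence $\Lambda_1\geq0$ there, and \eqref{ric} gives
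\[
\partial_t(\eta-\eta_1)\geq A\,(\eta-\eta_1),\qquad A=v(1-\om-2s)+3-k(\eta+\eta_1).
\]
It follows that $\eta\geq\eta_1$ on $[r_1,r_2]$. This is also true if $r_1=0$: in that case $A\to-3$ at the center, so near the center $\eta-\eta_1$ increases wherever it is negative, while it vanishes at $r=0$.

As \eqref{closed} is a closed condition and \eqref{strict} is an open one, both hold on all of $[r_1,R)$, and $\Lambda_1$ is strictly increasing there. Letting $r\to R$, we get $\lim\eta\geq\eta_1>4+g(R)$. This contradicts Lemma \ref{surface}.

Now $j(0)=0$. If $j$ were negative at some point, let $r_1\geq0$ be the last zero of $j$ before that point. By the above, $\Lambda(r_1)<0$. Then $\dot\eta=v\Lambda+\eta j<0$ immediately to the right of $r_1$. Since $k$ is nonincreasing, $j$ increases there, which is a contradiction. Thus $j\geq0$ everywhere, and hence $\Lambda<0$.
\end{proof}

\begin{lemm}\label{phi}
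We have $\eta+v\ell>0$ on $(0,R)$.
\end{lemm}

\begin{proof}
Let $\varphi=1/\eta-b-1/v=-(\eta+v\ell)/(v\eta)$. By Lemma \ref{surface}, $\varphi\to0$ as $r\to R$. From \eqref{ric}, \eqref{thermo} and \eqref{gdot},
\[
\partial_t\frac1\eta=\frac{vn}{\eta}\,\varphi+\frac{n+2g-3}{\eta}+k,\qquad
\partial_t\frac1v=-\chi-\frac{\om(1+g)}{g}+\frac{n+g-3}{v}.
\]
Since $g/v+k+\chi=1$, we obtain
\[
\dot\varphi=\Bigl(\frac{vn}{\eta}+n+2g-3\Bigr)\varphi+(n+2g-3)b+1+\frac{\om(1+g)}{g}-\dot b .
\]
Next,
\begin{equation}\label{bdot}
n^2\,\dot b=-(2+g)\dot\om-(1-\om)\dot g .
\end{equation}
Using $-\dot\om\leq\om(1-\om)v$ and $\om v\leq g(3-2\om)$, we get
\[
\dot b\leq\frac bn\bigl[\om v+g(1+2g-2\om)\bigr]\leq\frac{bg}{n}(2n-4)\leq2gb .
\]
Where $\varphi\geq0$ we have $v\geq\eta$, and so
\[
\dot\varphi\geq(2n-3)\varphi+1+(n-3)b\geq\tfrac78 .
\]
If $\varphi\geq0$ at some point of $(0,R)$, then $\varphi$ could not tend to $0$ at $R$. Hence $\varphi<0$.
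\end{proof}

\begin{lemm}\label{identity}
Let $\Omega=r^3p\,e^{\lambda+\nu}$ and $H=\Omega\xi^2(\xi\eta\ell j-\Delta\eta)$. Then
\begin{equation}\label{key}
\dot H=\Omega\xi^3\Bigl[v\,(F_0+jF_1)+k_1\eta^2(\eta+v\ell)\Bigr],
\end{equation}
where
\begin{align*}
F_0&=(n-3)\ell\Lambda+\om zK+gE+S\bigl((1+\om)z+g\bigr),\\
F_1&=2n\ell^2+S(1-3\ell)+\eta^2b_\tau .
\end{align*}
\end{lemm}

\begin{proof}
Put $J=j-g$ and $L=\Lambda+S=\eta-4-g-\om z-S$. Then
\[
\dot\xi=-J\xi,\qquad \dot c=vL\xi,\qquad \dot\eta=vL+\eta J .
\]
By \eqref{comm} with $\phi=\log p$, we have $\Delta v-\dot\xi v=-vL\xi$. By \eqref{comm} with $\phi=\eta$, it follows that
\[
\partial_t\Delta\eta=-vL^2\xi+v\,\Delta L+J\,\Delta\eta+\eta\,\Delta J+\eta J^2\xi .
\]
From \eqref{short} and $\Delta k=k_1\eta\xi$,
\[
\Delta L=(1-\om-s)\Delta\eta-(gE+\om zK+S\eta\chi)\xi,\qquad \Delta J=-k\,\Delta\eta-(gE+k_1\eta^2)\xi .
\]
By \eqref{basic},
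\[
\partial_t\log(\Omega\xi^2)=3-(1-\om)v-2J=-\bigl[(1-\om-s)v+J-k\eta\bigr].
\]
So the terms containing $\Delta\eta$ cancel in the derivative of $\Omega\xi^2\Delta\eta$. Using $g\eta=vS$, we arrive at
\begin{equation}\label{one}
-\frac{\partial_t(\Omega\xi^2\Delta\eta)}{\Omega\xi^3}=v\bigl[L^2+\om zK+S\eta\chi+(g+S)E\bigr]+k_1\eta^3-\eta J^2 .
\end{equation}

For the corrector we use
\begin{gather*}
\partial_t(\eta\ell)=(2\ell+1)\dot\eta+v\eta^2b_\tau,\qquad \eta\,\partial_tj=(j-3)\dot\eta+k_1v\eta^2,\\
\partial_t\log(\Omega\xi^3)=3-3j+\frac v\eta\bigl(3S-n(1+\ell)\bigr).
\end{gather*}
These give
\begin{align}
\frac{\partial_t(\Omega\xi^3\eta\ell j)}{\Omega\xi^3}
&=(j+3\ell j-3\ell)(v\Lambda+\eta j)+vj\eta^2b_\tau+k_1v\eta^2\ell\notag\\
&\qquad+3\eta\ell j(1-j)+v\ell j(3S-n-n\ell)\notag\\
&=\eta j^2+v\bigl[-3\ell\Lambda+j(2n\ell^2-2S-3S\ell+\eta^2b_\tau)\bigr]+k_1v\eta^2\ell .\label{two}
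\end{align}
Now add \eqref{one} and \eqref{two}, and substitute
\[
\eta(j^2-J^2)=vS(2j-g),\qquad \eta\chi=z-1-S+j,\qquad L^2-3\ell\Lambda=(n-3)\ell\Lambda+S^2 .
\]
The result is \eqref{key}.
\end{proof}

\begin{lemm}\label{positive}
We have $F_0+jF_1>0$ on $(0,R)$.
\end{lemm}

\begin{proof}
Recall that $\om\leq\frac34$, $n\geq\frac52$, $n\geq2+g$ and $b\leq\frac14$. By \eqref{causal}, \eqref{u}, $k\leq1$ and Lemma \ref{cone},
\begin{equation}\label{region}
\frac{\om(2+z)}{3-2\om}\leq S\leq\frac{2+z}{2},\qquad \max\{0,1-z\}\leq j\leq3-S,\qquad n\ell<2S .
\end{equation}
Insert Lemma \ref{omega} and \eqref{gtau} in \eqref{bdot}. Since $(1-\om)\eta=n(1+\ell)>0$, we get
\[
\eta^2b_\tau\geq\frac{2+g}{n^2}\,\om\eta K-S(1+\ell).
\]
Therefore
\begin{equation}\label{F1}
F_1\geq2n\ell^2-4S\ell+\frac{2+g}{n^2}\,\om\eta K .
\end{equation}

\smallskip
\noindent\emph{Case 1: $\ell\geq0$.} Here $K>n\ell\geq0$ and $z\geq(1-\om)z=n\ell+2+g$. By \eqref{F1} and $jS\leq(3-S)S\leq\frac94$,
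\[
jF_1\geq-\frac{2jS^2}{n}\geq-\frac95\,S .
\]
Write
\[
F_0=\bigl[n(n-3)\ell^2+\om zK\bigr]+gE+S\bigl[(1+\om)z+g-2(n-3)\ell\bigr].
\]
The first bracket is at least $n\ell^2(n-3+\om n)\geq0$, because $n-3\geq1-2\om$ and $n\geq2$. The term $gE$ is positive. The second bracket is at least $2+2g+(6-n)\ell$, and this is at least $2$. Indeed, this is clear if $n\leq6$. If $n>6$, then $\ell<2S/n<1$, so $(6-n)\ell\geq6-n\geq-g$. Hence $F_0+jF_1\geq S/5>0$.

\smallskip
\noindent\emph{Case 2: $\ell<0$.} Put
\[
\theta=-\ell=1-b\eta\in(0,1),\qquad \beta=n\theta=2+g-(1-\om)z .
\]
Since $K\geq-n\theta$ and $\om\eta\leq3S$, the last term in \eqref{F1} is at least $-3S\theta$. Thus $F_1\geq2\theta\beta+S\theta$, and
\[
F_0+jF_1\geq T_1+T_2+T_3+g(E+S),
\]
where
\[
T_1=(n-3+2j)\theta\beta,\qquad T_2=(2n-6+j)\theta S,\qquad T_3=z\bigl(\om K+(1+\om)S\bigr).
\]
We distinguish three subcases.

\smallskip
\emph{(a) $z\leq0$.} Then $j\geq1+|z|$, $S\leq1$, $K<0$, $\theta\geq\frac12$ and $\beta\geq2+g$. Hence
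\[
T_1>(2+g)|z|,\qquad T_2\geq0,\qquad T_3\geq-2|z|,\qquad g(E+S)\geq-g|z|,
\]
and the sum is positive.

If $z>0$ then $g(E+S)>0$. So in the other two subcases it suffices to prove that $T_1+T_2+T_3\geq0$.

\smallskip
\emph{(b) $z>0$ and $n\geq3$.} Here $T_1,T_2\geq0$. From $S\geq\om(2+z)/3$ we get
\[
T_3\geq\frac{\om z}{3}\bigl[(4-2\om)z-1+2\om\bigr].
\]
This is nonnegative if $z\geq\frac12$. If $z<\frac12$, then $T_3\geq-\frac18$. In that case $j\geq\frac12$, $\theta\geq\frac38$ and $\beta\geq\frac32$, so $T_1\geq\frac9{16}$.

\smallskip
\emph{(c) $z>0$ and $n<3$.} Put $\varepsilon=3-n=2\om-1-g\in(0,\frac12]$ and $\bar z=\min\{z,1\}$. Since $b\eta\geq\frac14\cdot\frac23$, we have $\theta\leq\frac56$. Since $j\geq1-\bar z$,
\[
j-2\varepsilon\geq-2\varepsilon z,\qquad 2j-\varepsilon\geq-\varepsilon\bar z^2 .
\]
Hence
\[
T_2+T_3\geq z\bigl[\om K+(1+\om-2\varepsilon\theta)S\bigr]\geq z\Bigl[\om K+\frac{8-7\om}{3}\,S\Bigr].
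\]
For $\om\leq\frac34$ we have $K\geq\frac z4-1$ and $\frac{8-7\om}{3-2\om}\geq\frac{11}6$. With the lower bound for $S$ in \eqref{region}, this gives
\[
T_2+T_3\geq\om z\Bigl[\frac z4-1+\frac{11}{18}(2+z)\Bigr]=\om z\,\frac{8+31z}{36}\geq\frac{13}{12}\,\om\bar z^2 .
\]
If $z\leq\frac12$, then $2j\geq1$ and $T_1\geq0$. If $z>\frac12$, then $\beta\leq\frac{15}8+g$, so
\[
\varepsilon\beta\leq(2\om-1-g)\bigl(\tfrac{15}8+g\bigr)\leq\tfrac{15}8(2\om-1)\leq\tfrac54\,\om .
\]
Therefore $T_1\geq-\varepsilon\beta\theta\bar z^2\geq-\frac{25}{24}\om\bar z^2$. As $\frac{25}{24}<\frac{13}{12}$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
By Lemmas \ref{phi}, \ref{identity} and \ref{positive}, and since $k_1\geq0$, the function $H$ is strictly increasing on $(0,R)$. At the center $H=O(r^3)$. It remains to compute its limit at the surface.

As $r\to R$, the functions $\xi,c,\eta,\ell,j$ and $\eta_\tau=\Lambda+\eta j/v$ stay bounded, while $p\to0$. In particular $\Omega\xi^3\eta\ell j\to0$. Since $\Delta=D-c\,\partial_\tau$ and $Dp=0$,
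\[
p\,\xi^2\Delta\eta=\xi\,D(pc)-c\,D(p\xi)-p\,\xi^2c\,\eta_\tau .
\]
By Lemma \ref{exist} we may differentiate \eqref{mu} in $\ka$ up to $h=0$. There $s=p=0$, $\mu=M'=0$ and $D\mu=M''$. Hence
\[
D(p\xi)\to0,\qquad D(pc)\to\frac{g(R)M''}{4\pi R^3}.
\]
Using $\lambda(R)+\nu(R)=0$ and $\xi\to-R'/R$, we conclude that
\[
0<\lim_{r\to R}H=\frac{g(R)}{4\pi R}\,R'M'' .
\]
By Lemma \ref{surface} we have $R'<0$, and therefore $M''<0$.
\end{proof}

\end{document}
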